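# Values of E-functions are independent of values of Mahler functions, and $e$ is not automatic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the values of Mahler functions and the values of Siegel E-functions at algebraic points generate linearly disjoint fields over $\overline{\mathbb Q}$. We also prove that, in every integer base, the expansion of an irrational real value of an E-function contains $p(n)$ distinct blocks of length $n$, with $p(n)/n\to\infty$. In particular, no finite automaton generates the digits of $e$. Both results come from a new approximation theorem for matrices of E-values. That theorem also gives the optimal linear independence measure announced by Chudnovsky in 1984, and shows that every transcendental E-value is an S-number.

## 1. Introduction

An *E-function* is a series $\sum a_nz^n/n!\in\overline{\mathbb Q}[[z]]$ that satisfies a nonzero linear differential equation over $\overline{\mathbb Q}(z)$, and for which the conjugates of $a_n$ and the least common denominator of $a_0,\dots,a_n$ are bounded by $c^{n+1}$ for some $c$. A *$q$-Mahler function*, where $q\ge2$, is a series $f\in\overline{\mathbb Q}[[z]]$ such that $f(z),f(z^q),f(z^{q^2}),\dots$ are linearly dependent over $\overline{\mathbb Q}(z)$. It is meromorphic in the unit disc. We use the following notation.

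- $\mathbf E$ is the ring of values of E-functions at algebraic points.
- $\mathbf E_{\mathbb Q}$ is the ring of values at rational points of E-functions with rational coefficients, and $F$ is its fraction field.
- $\overline{\mathbf E}$ is the algebraic closure in $\mathbb C$ of the fraction field of $\mathbf E$.
- $\mathbf M$ is the $\overline{\mathbb Q}$-algebra generated by all numbers $f(\alpha)$, where $f$ is $q$-Mahler for some $q$, and $\alpha$ is algebraic, $0<|\alpha|<1$, and not a pole of $f$.

For a sequence $\mathbf a$ over a finite alphabet, $p_{\mathbf a}(n)$ is the number of its distinct blocks of length $n$. When $\mathbf a$ is the base-$b$ expansion of $\xi$, we write $p(n,\xi,b)$.

### Previous results

Algebraic relations among E-values are described by the Siegel–Shidlovskii theorem and Beukers' refinement [Sh, Be]. For Mahler values the corresponding results are due to Nishioka, Philippon, and Adamczewski and Faverjon [Ni, Ph, AF1]. In particular, let $f_1,\dots,f_n$ be $q$-Mahler functions defined at $\alpha$, and let $\mathbf k$ be a number field containing $\alpha$ and their coefficients. Then the $\overline{\mathbb Q}$-linear relations among the $f_i(\alpha)$ are spanned by the $\mathbf k$-linear ones [AF1, Théorème 1.7]. Different $q$ and $\alpha$ are treated in [AF2, AF3]. To my knowledge, no general theorem relating $\mathbf E$ to $\mathbf M$ was known.

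A main motivation of [AF1] is the complexity of the digits of classical constants. Automatic sequences satisfy $p(n)=O(n)$ [Co], whereas Adamczewski and Bugeaud [AB] proved that $p(n,\xi,b)/n\to\infty$ for every algebraic irrational real $\xi$. Much less was known for $e$:

- $p(n,e,b)-n\to\infty$ (Adamczewski [Ad]);
- $\liminf p(n,e,b)/n\ge 8/7$ (Bugeaud and Kim [BK]);
- $\limsup p(n,e,b)/n\ge4/3$ (Bugeaud, Kaneko and Kim [BKK]).

For $\pi$, a recent preprint [Yu] obtains $\limsup p(n,\pi,b)/n\ge2$. None of these bounds excludes an automatic expansion.

### New results

**Theorem A.** *The algebra $\mathbf M$ and the field $\overline{\mathbf E}$ are linearly disjoint over $\overline{\mathbb Q}$. In particular $\mathbf M\cap\overline{\mathbf E}=\overline{\mathbb Q}$.*

So the theorem of [AF1] quoted above holds with $\overline{\mathbf E}$ in place of $\overline{\mathbb Q}$. A Mahler value $f(\alpha)$ either lies in $\mathbf k$ or is transcendental over the field generated by all E-values. For example, if $\tau$ is the Thue–Morse number, then $e$, $e^{\sqrt2}$ and $\tau$ are algebraically independent, and $\log\tau$ is transcendental.

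**Theorem B.** *Let $\beta$ be algebraic with $0<|\beta|<1$. Let $\mathbf a=(a_n)_{n\ge0}$ take finitely many values, all algebraic, and assume $\liminf p_{\mathbf a}(n)/n<\infty$. If $\sum a_n\beta^n$ lies in $\overline{\mathbf E}$, then it is algebraic.*

*Consequently, for every irrational real $\xi\in\overline{\mathbf E}$ and every integer $b\ge2$,*
$$\lim_{n\to\infty}\frac{p(n,\xi,b)}{n}=\infty .$$

Thus $e$, $\sin 1$, $J_0(1)$ and $\sqrt{1+e}$ are not automatic in any base. The theorem of [AB] is used only for the case of algebraic $\xi$.

Below, $\|\cdot\|$ is the maximum norm, and $H(P)$ is the largest absolute value of a coefficient of $P$.

**Theorem C.**

1. *Let $\xi_1,\dots,\xi_n\in\mathbf E_{\mathbb Q}$ be linearly independent over $\mathbb Q$, and let $\varepsilon>0$. There is $c>0$ such that $|x_1\xi_1+\dots+x_n\xi_n|\ge c\|x\|^{1-n-\varepsilon}$ for all nonzero $x\in\mathbb Z^n$.*
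2. *Let $\xi\in\overline{\mathbf E}$ be transcendental, and put $d=[F(\xi):F]$. For each $D\ge1$ there is $c>0$ such that $|P(\xi)|\ge cH(P)^{-6dD}$ for all nonzero $P\in\mathbb Z[Y]$ of degree at most $D$. So $\xi$ is an S-number in Mahler's classification.*

Part 1 was announced by Chudnovsky [Ch], but his zero estimate has a gap (see [FR2]). Its special case, that irrational elements of $\mathbf E_{\mathbb Q}$ have irrationality exponent $2$, was proved by Fischler and Rivoal [FR2], after Zudilin [Zu] had proved it under extra hypotheses. That transcendental E-values are S-numbers is conjectured in [FR1]. The best general exponent was $O(D^t)$, with $t$ depending on $\xi$ [AF4].

All three theorems are deduced from the following one.

**Theorem D.** *Let $\Lambda$ be an $r\times n$ matrix with entries in $\mathbf E_{\mathbb Q}$, where $1\le r<n$, and let $0<\kappa<n/r-1$. There is a nonzero subspace $U\subset\mathbb Q^n$ such that, for every sufficiently large $X$, the space $U$ is spanned by vectors $x\in\mathbb Z^n$ satisfying*
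$$\|x\|\le X,\qquad \|\Lambda x\|\le X^{-\kappa}.$$

Dirichlet's principle gives one such vector for any real matrix. The point of Theorem D is that $U$ does not depend on $X$.

### The method

Here is the simplest case. Let $f(z)=\sum_j z^{2^j}$, $\xi=f(1/2)$, $z_k=2^{-2^k}$ and $s_k=\xi-f(z_k)\in\mathbb Q$. Suppose that $\xi\in\mathbf E_{\mathbb Q}$, and consider polynomials $Q(z,Y)$ of degree at most $D$ in each variable. The first $4D$ Taylor coefficients of $Q(z,\xi-f(z))$ are linear forms in $Q$ with coefficients in $\mathbf E_{\mathbb Q}$.

For large $D$, apply Theorem D with $\kappa=3$ and $X=z_k^{-D}$. We get a fixed space $U\neq0$ spanned by integer polynomials with $Q(z_k,s_k)=O(z_k^{3D})$. These values are zero for large $k$, because $z_k^{-2D}Q(z_k,s_k)$ is an integer. So one fixed nonzero $Q$ vanishes at $(z_k,s_k)$ for all large $k$. This makes $f$ algebraic, which is false.

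Section 2 proves Theorem D. It uses Siegel's construction, the argument of Shidlovskii's lemma [Sh], and Chudnovsky's graded Padé approximants [Ch]. Two steps remove the need for a maximal rank statement, which is the difficulty in [Ch, Zu, FR2]. We work inside an extremal differential submodule, in the spirit of the Harder–Narasimhan filtration in [FW]. We then specialize the auxiliary variables by taking a leading Taylor coefficient.

Section 4 turns the example above into a general independence theorem in Robinson's asymptotic field [LR]. As in [CZ], Mahler values are approached through algebraic points lying on analytic hypersurfaces. Sections 3, 5 and 6 prove Theorems C, A and B.

## 2. Proof of Theorem D

E-functions form a ring that is stable under differentiation, under Galois conjugation of the coefficients, and under $z\mapsto\alpha z$ for algebraic $\alpha$. So we may always evaluate at $z=1$. The coefficients of an E-function lie in a number field, and their coordinates in a $\mathbb Q$-basis of that field define E-functions with rational coefficients. Hence $\overline{\mathbf E}$ is the algebraic closure of $F$.

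We use one deep result.

**André's theorem** [An, Théorèmes 4.2 and 4.3]. *Every E-function is annihilated by a monic differential operator with coefficients in $\overline{\mathbb Q}[z,1/z]$.*

If the function has rational coefficients, a $\mathbb Q$-linear projection $\overline{\mathbb Q}\to\mathbb Q$ fixing $1$ turns this operator into one over $\mathbb Q[z,1/z]$.

Constant factors in the two inequalities of Theorem D are harmless, since we may rescale $X$ and start from a slightly larger $\kappa$.

**Proposition 2.1.** *Let $\Phi$ be an $r\times n$ matrix of E-functions with rational coefficients, where $1\le r<n$. Suppose that there are square matrices $B,\widetilde B$ over $\mathbb Q[z,1/z]$ such that the operators $\nabla=\frac d{dz}+B$ and $\widetilde\nabla=\frac d{dz}+\widetilde B$ satisfy $\widetilde\nabla\circ\Phi=\Phi\circ\nabla$. Then Theorem D holds for $\Lambda=\Phi(1)$.*

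*Proof.* **Step 1: an extremal subspace.** Call a subspace $\mathcal W\subset\mathbb Q(z)^n$ *stable* if $\nabla\mathcal W\subset\mathcal W$. Let $\rho(\mathcal W)$ be the dimension of the $\mathbb Q((z))$-span of $\Phi\mathcal W$.

For stable $\mathcal W$, the module $\mathcal W\cap\mathbb Q[z]^n$ is a direct summand of $\mathbb Q[z]^n$. Let $N$ be a matrix over $\mathbb Z[z]$ whose columns form a basis of it. Then $N$ has a left inverse over $\mathbb Q[z]$. So $N(1)$ is injective, and
$$\nabla\circ N=N\circ\Big(\frac d{dz}+B_{\mathcal W}\Big)\quad\text{with $B_{\mathcal W}$ over }\mathbb Q[z,1/z].\tag{1}$$

Among the nonzero stable subspaces that minimize $\rho(\mathcal W)/\dim\mathcal W$, choose one, $\mathcal U$, of least dimension. Put $u=\dim\mathcal U$ and $\rho=\rho(\mathcal U)$, so that $\rho/u\le r/n$. We show that $U=N(1)\mathbb Q^u$ works, where $N$ is the matrix attached to $\mathcal U$. If $\rho=0$ this is clear, so assume $\rho\ge1$.

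Replace $(\Phi,B)$ by $(\Phi N,B_{\mathcal U})$. Now $\Phi$ has $u$ columns and rank $\rho$. Every nonzero proper stable subspace $\mathcal W\subset\mathbb Q(z)^u$ satisfies $u\rho(\mathcal W)-\rho\dim\mathcal W\ge1$, and hence
$$\frac{\rho(\mathcal W)}{\dim\mathcal W}\ge(1+u^{-2})\frac\rho u.\tag{2}$$
We must show that $\mathbb Q^u$ itself is spanned by small vectors. Since $\kappa<u/\rho-1$, we can fix $\eta>0$ such that
$$(1-\eta)(1+u^{-2})>1,\qquad \frac{(1-\eta)u}{(1+2\eta u)\rho}-1>\kappa.\tag{3}$$

**Step 2: a uniform bound for orders of minors.** For each stable $\mathcal W$ of dimension $s\ge1$, choose a $u\times s$ basis matrix $Z_{\mathcal W}$ in which some $s$ rows form the identity matrix. We claim that the nonzero minors of $\Phi Z_{\mathcal W}$ have order at most $c_0$ at $z=0$, with $c_0$ independent of $\mathcal W$.

By (1), after extending scalars to the meromorphic germs at $1$, the space $\mathcal W$ has a basis of holomorphic solutions of $\nabla y=0$. The minors of all matrices of such solutions lie in one finite-dimensional complex vector space $\mathcal H$ of germs. By Cramer's rule, each entry of $Z_{\mathcal W}$ is a quotient of two elements of $\mathcal H$.

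Fix a $\mathbb C(z)$-basis of $\mathbb C(z)\mathcal H$. The coordinates of elements of $\mathcal H$ in this basis are rational functions of bounded degree. If $h_1,h_2\in\mathcal H$ and $h_1/h_2$ is rational, then $h_1/h_2$ is a quotient of two such coordinates. So the entries of $Z_{\mathcal W}$ have bounded degree.

It follows that each minor of $\Phi Z_{\mathcal W}$, multiplied by a suitable nonzero polynomial, lies in a fixed finite-dimensional space of power series. The nonzero elements of such a space have bounded order. This proves the claim.

**Step 3: Siegel's construction.** Let $L$ be a large integer, and put $T=\lfloor(1-\eta)uL/\rho\rfloor$. Implied constants do not depend on $L$. Write $\Phi=\sum\Phi_tz^t/t!$. For unknown $x_l\in\mathbb Z^u$, put
$$P=\sum_{l<L}\frac{L!}{l!}x_lz^l\in\mathbb Z[z]^u,\qquad R=\Phi P=L!\sum_{t\ge0}\Big(\sum_{l<L,\ l\le t}\binom tl\Phi_{t-l}\,x_l\Big)\frac{z^t}{t!}.$$

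Since $\mathbb Q[[z]]$ is a discrete valuation ring, some $\rho$ rows of $\Phi$ generate the $\mathbb Q[[z]]$-module spanned by all its rows. The condition $R\equiv0\pmod{z^T}$ therefore amounts to $\rho T\le(1-\eta)uL$ linear equations in $uL$ unknowns. After clearing denominators, their coefficients are integers of size $e^{O(L)}$. Siegel's lemma gives a nonzero solution with $\|x_l\|\le e^{O(L)}$. Hence
$$\max_{|z|\le2}\|P(z)\|\le e^{O(L)}L!,\qquad \max_{|z|\le2}\|R(z)\|\le e^{O(L)}\frac{L!}{T!}.\tag{4}$$

Choose $g=az^\nu$, with positive integers $a$ and $\nu$, such that $gB$ and $g\widetilde B$ have entries in $\mathbb Z[z]$. Put $\theta=g\nabla$ and $\widetilde\theta=g\widetilde\nabla$. For all $j\ge0$,
$$\theta^jP\in\mathbb Z[z]^u,\qquad\deg\theta^jP\le L+O(j),\qquad\Phi\,\theta^jP=\widetilde\theta^jR\equiv0\pmod{z^T}.$$

**Step 4: the zero estimate.** Let $\mathcal W$ be the $\mathbb Q(z)$-span of all the $\theta^jP$, and let $s$ be its dimension. It is stable, and the columns of $W=(P,\theta P,\dots,\theta^{s-1}P)$ form a basis of it. We have $W=Z_{\mathcal W}Q$, where $Q$ is an invertible $s\times s$ submatrix of $W$.

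Choose $\rho(\mathcal W)$ independent rows of $\Phi Z_{\mathcal W}$, and complete them by standard unit rows to an invertible $s\times s$ matrix $\Psi$. By Step 2, $\operatorname{ord}_0\det\Psi\le c_0$. In $\Psi Q$, the chosen rows are divisible by $z^T$ and the other rows are polynomial. Therefore
$$\rho(\mathcal W)\,T-c_0\le\operatorname{ord}_0\det Q\le\deg\det Q\le sL+O(1).\tag{5}$$

If $s<u$, then by (2) the left side is at least $(1+u^{-2})(1-\eta)sL-O(1)$. This contradicts (3) for large $L$. So $s=u$ and $\det W=\pm\det Q\ne0$. Now (5) gives
$$\mu:=\operatorname{ord}_1\det W\le uL-\rho T+O(1)\le\eta uL+O(1).$$

**Step 5: the vectors $(\theta^jP)(1)$ with $0\le j<\mu+u$ span $\mathbb Q^u$.** Suppose that a nonzero row vector $y_0$ annihilates them all. Let $y$ be the solution of $y'=yB$ near $1$ with $y(1)=y_0$. Then
$$y\,\theta^jP=\Big(g\frac d{dz}\Big)^j(yP).$$
As $g(1)\neq0$, the function $yP$ vanishes at $1$ to order at least $\mu+u$. So $yW$ vanishes there to order at least $\mu+1$. Multiplying by the adjugate of $W$, we see that $(\det W)\,y$ does too. This contradicts $y_0\ne0$.

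**Step 6: sizes.** Apply Cauchy's inequality $j$ times, shrinking the radius by $1/j$ each time. For every entire vector function $y$ and $j\geq 1$, this gives
$$\|(\theta^jy)(1)\|\le(cj)^j\max_{|z|\le2}\|y(z)\|,$$
with $c$ fixed. The same holds for $\widetilde\theta$. By (4), the integer vectors $x=(\theta^jP)(1)$ of Step 5 satisfy, for large $L$,
$$\|x\|\le L^{(1+2\eta u)L},\qquad\|\Phi(1)x\|\le L^{(1+2\eta u-(1-\eta)u/\rho)L}.$$
Given a large $X$, take the largest $L$ with $L^{(1+2\eta u)L}\le X$. Then $\log X\sim(1+2\eta u)L\log L$, and (3) gives $\|\Phi(1)x\|\le X^{-\kappa}$. ∎

*Proof of Theorem D.* By André's theorem there is a column $\mathbf f$ of $m$ E-functions with rational coefficients such that every entry of $\Lambda$ is a coordinate of $\mathbf f(1)$, and $\mathbf f'=A\mathbf f$ with $A$ over $\mathbb Q[z,1/z]$. Write $\Lambda_{ij}=a^0_{ij}\mathbf f(1)$, where $a^0_{ij}$ is a standard unit row.

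For each pair $(i,j)$, introduce a row $a_{ij}$ of $m$ indeterminates. Let $a$ denote all $rnm$ of them, and let $S_M\subset\mathbb Q[a]$ be the space of homogeneous polynomials of degree $M$. Extend $d/dz$ to a derivation $\mathcal D$ of $\mathbb Q((z))[a]$ by $\mathcal Da_{ij}=-a_{ij}A$. Then $\mathcal D(a_{ij}\mathbf f)=0$. So $\mathcal D$ commutes with the map
$$\Phi:\ \mathbb Q((z))\otimes S_M^{\,n}\to\mathbb Q((z))\otimes S_{M+1}^{\,r},\qquad(\Phi P)_i=\sum_{j=1}^n\big(a_{ij}\mathbf f(z)\big)P_j .$$

The ratio of the dimensions of source and target is $\frac nr\cdot\frac{M+1}{M+rnm}$. Fix $M$ so large that this exceeds $\kappa+1$. In the monomial bases, $\Phi$ satisfies the hypotheses of Proposition 2.1. We obtain a nonzero subspace $U'\subset S_M^{\,n}$ that, for every large $X$, is spanned by vectors $P$ of integer polynomials with the following properties. The coefficients of $P$ are at most $X$ in absolute value, and those of
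$$R_i(a)=\sum_j\big(a_{ij}\mathbf f(1)\big)P_j(a)\qquad(1\le i\le r)$$
are at most $X^{-\kappa}$.

Choose a multi-index $\nu$ of least total order such that the linear map
$$\varphi:U'\to\mathbb Q^n,\qquad\varphi(P)=(\partial_a^\nu P)(a^0)$$
is nonzero. All derivatives of lower order of elements of $U'$ vanish at $a^0$. So Leibniz's rule gives
$$(\partial_a^\nu R_i)(a^0)=\sum_j\Lambda_{ij}\,\varphi(P)_j\qquad(P\in U').$$
Thus $U=\varphi(U')$ is nonzero, does not depend on $X$, and is spanned by integer vectors $x$ with $\|x\|=O(X)$ and $\|\Lambda x\|=O(X^{-\kappa})$. ∎

## 3. Proof of Theorem C

**Part 1.** We may assume $n\ge2$. Apply Theorem D to $\Lambda=(\xi_1,\dots,\xi_n)$ with $\kappa=n-1-\delta$, where $0<\delta<1$. Let $u=\dim U$, and fix a basis $e_1,\dots,e_u$ of the lattice $U\cap\mathbb Z^n$. Express $u$ independent small vectors in this basis. Cramer's rule gives
$$0<|\Lambda e_1|\ll X^{u-1-\kappa}.$$
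Letting $X\to\infty$ forces $u=n$.

Any nonzero $x\in\mathbb Z^n$ can therefore be completed to a basis of $\mathbb Q^n$ by $n-1$ small vectors. Cramer's rule now gives
$$1\ll X^{n-1}|\Lambda x|+\|x\|X^{\delta-1}.$$
Take $X^{1-\delta}=c\|x\|$ with $c$ a large constant. Then $|\Lambda x|\gg\|x\|^{-(n-1)/(1-\delta)}$, and $\delta$ is arbitrarily small.

**Part 2.** Put $n=2dD$. Choose an $F$-basis $\omega_1,\dots,\omega_d$ of $F(\xi)$, scaled so that $\xi^j=\sum_i\Lambda_{ij}\omega_i$ with $\Lambda_{ij}\in\mathbf E_{\mathbb Q}$ for $0\le j<n$. Apply Theorem D with $\kappa=2D-3/2$. It gives a fixed nonzero space $U$ of polynomials of degree less than $n$, spanned by integer polynomials $Q$ with $H(Q)\le X$ and $|Q(\xi)|\ll X^{-\kappa}$.

Let $P\in\mathbb Z[Y]$ be nonconstant and irreducible, of degree at most $D$ and height $H$. With finitely many exceptions, $P$ does not divide every element of $U$. So it is coprime to one of these $Q$, which is nonconstant for large $X$. The resultant is a nonzero integer. Writing it as a combination of $P$ and $Q$ gives
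$$1\ll H^nX^D|P(\xi)|+H^nX^{1/2-D}.$$
Take $X^{D-1/2}=cH^n$ with $c$ large. Then $X^D\ll H^{2n}$, so $|P(\xi)|\gg H^{-3n}$. The finitely many exceptions only affect the constant, since $\xi$ is transcendental. The bound extends to reducible $P$ by Gelfond's inequality $\prod H(P_i)\ll H(\prod P_i)$. ∎

## 4. A general independence theorem

### The setting

Fix a *scale*, that is, a sequence of positive integers $w_k\to\infty$. Fix also a nonprincipal ultrafilter on the indices $k$. Limits in $k$ are taken along the ultrafilter, and "almost all $k$" means all $k$ in one of its sets. Sequences need only be defined, and estimates need only hold, for almost all $k$.

For a complex sequence $x=(x_k)$, put
$$v(x)=\lim_k\frac{-\log|x_k|}{w_k}\in[-\infty,+\infty].$$
The sequences with $v>-\infty$ form a ring, and those with $v=+\infty$ form a maximal ideal. The quotient is a field $\mathcal C$. It contains $\mathbb C$ as the constant sequences, and $v$ is a valuation on $\mathcal C$ that is trivial on $\mathbb C$. Put
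$$\mathcal O=\{x\in\mathcal C:v(x)\ge0\},\qquad I_T=\{x\in\mathcal C:v(x)\ge T\}.$$

Write $h(y_1,\dots,y_n)$ for the absolute logarithmic Weil height of $(1:y_1:\dots:y_n)$. Liouville's inequality states that $\big|\log|y|\big|\le d\,h(y)$ for $y\ne0$ in a number field of degree $d$.

Call a sequence $\beta=(\beta_k)$ in a number field *admissible* if, for some constant $c$,
$$0<|\beta_k|<1,\qquad h(\beta_k)\le c\log\frac1{|\beta_k|},\qquad\log\frac1{|\beta_k|}\le c\,w_k.\tag{6}$$
For example, a nonzero algebraic constant of modulus less than $1$ is admissible. Let $\Gamma(\beta)\subset\mathcal C^\times$ be the group of classes of those sequences $(\beta_k^{n_k})$, with $n_k\in\mathbb Z$, that have finite valuation.

Let $\beta_1,\dots,\beta_l$ be admissible sequences in a number field $K$, where $l\geq1$. A *monomial* is a product $\gamma_1\cdots\gamma_l$ with $\gamma_j\in\Gamma(\beta_j)\cap\mathcal O$. Let $\mathcal R(K;\beta_1,\dots,\beta_l)$ be the ring of those $x\in\mathcal O$ that, for every $T$, are congruent modulo $I_T$ to a finite $K$-linear combination of monomials.

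These rings form a directed family. Let $\mathcal M\subset\mathcal C$ be the fraction field of their union. It contains $\overline{\mathbb Q}$.

**Theorem 4.1.** *For every scale, $\mathcal M$ and $\overline{\mathbf E}$ are linearly disjoint over $\overline{\mathbb Q}$.*

Theorem D enters only through the next lemma.

**Lemma 4.2.** *Let $y_1,\dots,y_n$ be sequences in a number field of degree $d$, whose classes lie in $\mathcal O$ and are linearly independent over $\mathbb Q$. Let $t>0$ satisfy*
$$\lim_k h(y_{1,k},\dots,y_{n,k})/w_k\le t.$$
*Then the images of the $y_j$ in $\mathcal O/I_{(2d+2)t}$ span an $F$-vector space of dimension at least $n/(2d+2)$.*

*Proof.* Let $r$ be this dimension. Liouville's inequality gives $v(y_1)\le dt$, so $r\ge1$. Suppose that $n/r>2d+2$. After scaling a basis of the span, we can write
$$y_j=\sum_{i=1}^r\Lambda_{ij}e_i+\varepsilon_j,\qquad\Lambda_{ij}\in\mathbf E_{\mathbb Q},\quad v(e_i)\ge0,\quad v(\varepsilon_j)\ge(2d+2)t.$$

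Apply Theorem D to $\Lambda$ with $\kappa=2d+1$, and fix a nonzero $x^0\in U$. By linear independence, $\sum_jx^0_jy_{j,k}\ne0$ for almost all $k$. For such $k$, the form $x\mapsto\sum_j x_jy_{j,k}$ does not vanish on $U$. Taking $X=e^{tw_k}$, we find for almost all $k$ a vector $x_k\in\mathbb Z^n$ with
$$\|x_k\|\le e^{tw_k},\qquad\|\Lambda x_k\|\le e^{-(2d+1)tw_k},\qquad\phi_k:=\sum_jx_{j,k}y_{j,k}\ne0.$$

The identity $\phi_k=\sum_i(\Lambda x_k)_ie_{i,k}+\sum_jx_{j,k}\varepsilon_{j,k}$ gives $v(\phi)\ge(2d+1)t$. But $\lim h(\phi_k)/w_k\le2t$, so Liouville's inequality gives $v(\phi)\le2dt$. This is a contradiction. ∎

### Proof of Theorem 4.1

Over an algebraically closed field, algebraically independent extensions are linearly disjoint [La, Chapter VIII, Theorem 4.12]. The field $\overline{\mathbf E}$ has a transcendence basis inside $\mathbf E_{\mathbb Q}$. It is therefore enough to rule out the following situation:

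- $\lambda=(\lambda_1,\dots,\lambda_s)$ is a tuple of algebraically independent elements of $\mathbf E_{\mathbb Q}$;
- $G$ is a nonzero polynomial in $Y=(Y_1,\dots,Y_s)$ with coefficients in $\mathcal R(K;\beta_1,\dots,\beta_l)$;
- $G(\lambda)=0$.

We show that this forces a certain dimension to grow exponentially, although it is bounded by a polynomial.

**Choice of constants.** Extend $v$ to $\mathcal C[Y]$ by taking the least valuation of a coefficient. By Gauss's lemma, this extension is additive on products. Fix a positive integer $g\ge v(G)$.

Let $d=[K:\mathbb Q]$, and let $c\ge1$ be an integer for which all the $\beta_j$ satisfy (6). Put
$$C=4lc(d+1),\qquad T_i=(2C)^igC^2\quad(i\ge0).$$
Fix $m\ge1$ so large that
$$2^{m(m-1)/2}\ge2C\,T_m^{\,l}.\tag{7}$$

Choose a polynomial $G^*$ with $v(G-G^*)\ge T_m$ whose coefficients are finite $K$-linear combinations of monomials. Then $v(G^*)\le g$ and $G^*(\lambda)\in I_{T_m}$.

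The exponents $n_k=\lceil w_k/\log(1/|\beta_{j,k}|)\rceil$ define an element $\pi_j\in\Gamma(\beta_j)$ with $1\le v(\pi_j)\le1+c$. Choose a finite set $B_j\subset\Gamma(\beta_j)$ containing $1$, $\pi_j^{-1}$, and the $j$-th factor of each monomial used in $G^*$. Write $B_j^J$ for the set of products of $J$ elements of $B_j$, and put
$$\Sigma_J=\{\gamma_1\cdots\gamma_l:\ \gamma_j\in B_j^J\cap\mathcal O\}.$$
Let $V_J$ be the $K$-span of $\Sigma_J$. The cardinality of $\Sigma_J$ is bounded by a polynomial in $J$. Multiplication by a coefficient of $G^*$ maps $V_J$ into $V_{J+1}$.

For integers $J\ge0$ and $T\ge1$, define three dimensions:

- $H(J,T)$ is the $\mathbb Q$-dimension of the image of $V_J$ in $\mathcal O/I_T$;
- $H_F(J,T)$ is the $F$-dimension of the $F$-span of that image;
- $D(J,T)$ is the $\mathbb Q$-dimension of the $K$-span, in $\mathcal C$, of $\{\sigma\in\Sigma_J:v(\sigma)<T\}$.

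They are nondecreasing in both variables, and $1\le H_F\le H\le D$. We prove three further inequalities.

**(a)** $D(J,T)\le C\,H_F(J,CT)$.

Let $\sigma\in\Sigma_J$ with $v(\sigma)<T$. Each factor of $\sigma$ has valuation in $[0,T)$. So $\sigma$ is represented by $\prod_j\beta_{j,k}^{n_{j,k}}$, where
$$|n_{j,k}|\le N_{j,k}:=Tw_k/\log(1/|\beta_{j,k}|).$$
Any family of such products has joint height at most $2\sum_jN_{j,k}h(\beta_{j,k})\le2lcTw_k$. Multiplying them by the elements of a fixed $\mathbb Q$-basis of $K$ adds $O(1)$ to this height.

Thus Lemma 4.2 applies, with $t=2lcT$, to a basis of the space defining $D(J,T)$. Since $(2d+2)t=CT$ and $2d+2\le C$, we get (a).

**(b)** $D(J,T)\le T^l\,D(J+T,C)$.

If $\gamma_j\in B_j^J$ and $0\le v(\gamma_j)<T$, then $\gamma_j=\pi_j^{a_j}\gamma_j'$ with
$$0\le a_j<T,\qquad\gamma_j'\in B_j^{J+T},\qquad0\le v(\gamma_j')<1+c.$$
The product $\gamma_1'\cdots\gamma_l'$ lies in $\Sigma_{J+T}$ and has valuation less than $l(1+c)\le C$. There are $T^l$ choices of the integers $a_1,\dots,a_l$. This gives (b).

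**(c)** $H(J+1,T)\ge H(J,T-g)+H_F(J+1,T)$ for $g<T\le T_m$.

Let $W$ be the image of $V_{J+1}$ in $\mathcal O/I_T$. Since the $\lambda_i$ are algebraically independent, $Y\mapsto\lambda$ identifies $\mathbb Q(Y)$ with a subfield of $F$. This defines a $\mathbb Q(Y)$-linear map
$$W\otimes_{\mathbb Q}\mathbb Q(Y)\longrightarrow\mathcal O/I_T.$$
Its source has dimension $H(J+1,T)$, and its image has dimension at least $H_F(J+1,T)$. Its kernel contains the class of $yG^*$ for every $y\in V_J$.

Let $y_1,\dots,y_n\in V_J$ be $\mathbb Q$-linearly independent modulo $I_{T-g}$, with $n=H(J,T-g)$. If $q_1,\dots,q_n\in\mathbb Q[Y]$ are not all zero, then $v(\sum q_iy_i)<T-g$. Hence $v(G^*\sum q_iy_i)<T$. So the classes of the $y_iG^*$ are independent over $\mathbb Q(Y)$, and (c) follows.

**The contradiction.** Fix $J\ge0$ and $0\le i<m$. For $1\le a\le CT_i/g$, inequalities (c) and (a) give
$$H(J+a,\,CT_i+ag)-H\big(J+a-1,\,CT_i+(a-1)g\big)\ \ge\ H_F(J,CT_i)\ \ge\ \frac{H(J,T_i)}C.$$
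Sum over $a$. Since $CT_i/g\le T_{i+1}-T_i$ and $T_i/g\ge2^i$, we obtain
$$H(J+T_{i+1}-T_i,\ T_{i+1})\ge2^iH(J,T_i).$$
This holds for all $J$. Chaining these inequalities gives
$$H(J+T_m,T_m)\ge2^{m(m-1)/2}H(J,T_0).$$

On the other hand, (b), (a) and $C^2\le T_0$ give
$$H(J+T_m,T_m)\le T_m^{\,l}\,D(J+2T_m,C)\le C\,T_m^{\,l}\,H(J+2T_m,T_0).$$
By (7), it follows that $H(J+2T_m,T_0)\ge2H(J,T_0)$ for every $J\ge0$. So $H(J,T_0)$ grows exponentially in $J$. But $H(J,T_0)\le d\,|\Sigma_J|$, which is bounded by a polynomial in $J$. This contradiction proves Theorem 4.1. ∎

Both applications use the following observation.

**Lemma 4.3.** *If $(y_k)$ is a sequence in a number field with $h(y_k)=O(w_k)$, then its class lies in $\mathcal M$.*

*Proof.* We may assume $y_k\ne0$ for almost all $k$. By Liouville's inequality, $\big|\log|y_k|\big|\le Nw_k$ for some positive integer $N$. Then $(3^{-(N+1)w_k}y_k)$ and $(3^{-(N+1)w_k})$ are both admissible, and $y$ is their quotient. ∎

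## 5. Proof of Theorem A

Fix any scale. By Theorem 4.1, it suffices to show that each Mahler value $f(\alpha)$ lies in $\mathcal M$.

We use the following standard facts (see [Ni, AF1]). A $q$-Mahler function $f$ is a coordinate of a vector $\mathbf f=(f_i)$ of convergent power series with coefficients in a number field, which satisfies $\mathbf f(z)=A(z)\mathbf f(z^q)$ for a matrix $A$ over $\overline{\mathbb Q}(z)$.

We first remove poles by differentiating, as in [BBC] and [AF1]. Choose $j_0$ so that $\alpha_0=\alpha^{q^{j_0}}$ lies in the open disc of convergence of $\mathbf f$, and $A$ has no pole in $0<|z|\le|\alpha_0|$. Iterating the system gives
$$f(z)=\sum_ib_i(z)f_i(z^{q^{j_0}}),\qquad b_i\in\overline{\mathbb Q}(z).$$
Take the constant term of the Laurent expansion at $\alpha$. It shows that, for some $s$, the number $f(\alpha)$ is a $\overline{\mathbb Q}$-linear combination of the coordinates of $\mathbf g(\alpha_0)$, where $\mathbf g=(\mathbf f,\mathbf f',\dots,\mathbf f^{(s)})$.

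Differentiating the system gives $\mathbf g(z)=B(z)\mathbf g(z^q)$, where $B$ is a matrix over $\overline{\mathbb Q}(z)$ with no pole in $0<|z|\le|\alpha_0|$. Define $j_k$ by $q^{j_k}\le w_k<q^{j_k+1}$, and put $\gamma_k=\alpha_0^{q^{j_k}}$. Then
$$\mathbf g(\alpha_0)=B(\alpha_0)B(\alpha_0^q)\cdots B(\alpha_0^{q^{j_k-1}})\ \mathbf g(\gamma_k).$$

The entries of $B(\alpha_0^{q^i})$ lie in a fixed number field and have joint height $O(q^i)$. So the entries of the matrix product have height $O(w_k)$. By Lemma 4.3 they define elements of $\mathcal M$.

The class $\gamma$ of $(\gamma_k)$ is a monomial for the constant admissible sequence $\alpha_0$, and $v(\gamma)>0$. For every $N$, Taylor's formula shows that each coordinate of $(\mathbf g(\gamma_k))$ is congruent modulo $I_{Nv(\gamma)}$ to a polynomial in $\gamma$ over a fixed number field $K$. So these coordinates lie in $\mathcal R(K;\alpha_0)$.

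Hence the coordinates of $\mathbf g(\alpha_0)$ lie in $\mathcal M$, and so does $f(\alpha)$. ∎

## 6. Proof of Theorem B

Put $\xi=\sum a_n\beta^n$ and $p=p_{\mathbf a}$, and let $K$ be a number field containing $\beta$ and the $a_n$. If $\mathbf a$ is eventually periodic, then $\xi$ is algebraic, so assume it is not. We find a scale for which $\xi\in\mathcal M$. Theorem 4.1 then gives the first assertion. The construction uses reduced Rauzy graphs, a standard tool for words of low complexity (see [Fe]).

For a finite or infinite word $u=u_0u_1\cdots$, put $[u]=\sum u_i\beta^i$. If $u$ is finite, then $[uu']=[u]+\beta^{|u|}[u']$ and $h([u])=O(|u|)$.

**The scale.** There is an integer $c$ such that $p(2N)\le cN$ for infinitely many $N$. Since $p$ is nondecreasing, each such interval $[N,2N)$ contains an $n$ with
$$p(n)\le cn,\qquad p(n+1)-p(n)\le c.\tag{8}$$
Let $(w_k)$ be an increasing sequence of integers $n$ satisfying (8).

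**A graph of bounded size.** Fix $n=w_k$, and let $x_m=a_m\cdots a_{m+n-1}$. Call a block of length $n$ *marked* if it equals $x_0$, or if it is followed in $\mathbf a$ by at least two different letters. By (8), there are at most $c+1$ marked blocks. There are at most $2c+1$ pairs consisting of a marked block and a letter that follows it.

An unmarked $x_m$ determines $x_{m+1}$. Since $\mathbf a$ is not eventually periodic, no block repeats within a run of consecutive unmarked $x_m$. So the positions $0=m_0<m_1<\cdots$ of the marked blocks satisfy $m_{i+1}-m_i\le cn$. Moreover, the pair $e_i=(x_{m_i},a_{m_i+n})$ determines both $x_{m_{i+1}}$ and the word
$$u_{e_i}=a_{m_i}\cdots a_{m_{i+1}-1}.$$

Form a directed graph whose vertices are the marked blocks and whose edges are these pairs. The edge $e_i$ goes from $x_{m_i}$ to $x_{m_{i+1}}$ and has label $u_{e_i}$. Then $\mathbf a$ is the label of the infinite walk $e_0e_1\cdots$.

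If an edge $e$ goes from $x$ to $x'$, then $x$ is a prefix of $u_ex'$. By induction the same holds for walks. In particular:

$(*)$ *If a walk from $x$ has a label of length at most $n$, then that label is a prefix of $x$.*

The graphs have bounded size. So for almost all $k$ we can identify them with one fixed graph. The labels and the infinite walk still depend on $k$.

**Short loops.** Call an edge $e$ *short* if $\lim|u_e|/w_k=0$, and *long* otherwise. A *short loop* is a nonempty closed walk in the fixed graph made of short edges.

Let $u$ and $u'$ be the labels of two short loops at the same vertex $x$. By $(*)$, for almost all $k$ both $uu'$ and $u'u$ are prefixes of $x$. So $uu'=u'u$, and hence $u^\infty=u'^\infty$.

If $x$ lies on a short loop, fix one based at $x$, with label $u$, and put
$$P_x=[u^\infty]=\frac{[u]}{1-\beta^{|u|}}.$$
Otherwise put $P_x=0$. For an edge $e$ from $x$ to $x'$, put
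$$y_e=[u_e]+\beta^{|u_e|}P_{x'}-P_x.$$
The $P_x$ and $y_e$ are sequences in $K$ of height $O(w_k)$. By Lemma 4.3 their classes lie in $\mathcal M$.

Suppose that $e$ lies on a short loop, with label $u_eu'$. Then $u'u_e$ labels a short loop at $x'$, and $(u_eu')^\infty=u_e(u'u_e)^\infty$. So $y_e=0$ for almost all $k$.

Telescoping gives
$$\xi=\sum_{i\ge0}\beta^{m_i}[u_{e_i}]=P_{x_0}+\sum_ey_es_e,\qquad s_e=\sum_{i:\ e_i=e}\beta^{m_i}.$$
It remains to show that $s_e\in\mathcal R(K;\beta)$ when $e$ lies on no short loop.

**The remaining sums are sparse.** There is $\delta>0$ such that, for almost all $k$, every long edge has a label of length at least $\delta w_k$. Fix $T>0$. Among the indices $i$ with $m_i<Tw_k$, at most $T/\delta+1$ have $e_i$ long.

If $e$ is short and lies on no short loop, then any two occurrences of $e$ in the walk are separated by a long edge. So, whether $e$ is long or short, $s_e$ has at most $T/\delta+2$ terms with $m_i<Tw_k$.

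The number of these terms is therefore constant for almost all $k$. Listed by increasing exponent, they define finitely many monomials for the constant admissible sequence $\beta$. The sum of the other terms has modulus at most $|\beta|^{Tw_k}/(1-|\beta|)$, so it lies in $I_{T\log(1/|\beta|)}$. Since $T$ is arbitrary, $s_e\in\mathcal R(K;\beta)$. Hence $\xi\in\mathcal M$, which proves the first assertion.

Finally, let $\xi\in\overline{\mathbf E}$ be real, and suppose that $\liminf p(n,\xi,b)/n<\infty$. The first assertion, with $\beta=1/b$, shows that $\xi$ is algebraic. By the theorem of [AB] quoted in the introduction, $\xi$ is rational. ∎

**Limits of the method.** The proof gives no rate of growth for $p(n,\xi,b)/n$. It does not apply to $\pi$ or $\log2$, which are not known to lie in $\overline{\mathbf E}$. The factorial decay in (4) is what makes the loss in Siegel's lemma negligible, however small $\eta$ is.
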